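\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\g}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}

\title{Small cuts in commutative graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homology of Kontsevich's commutative graph complex grows superexponentially with the rank $n$. We prove that this growth does not take place near the trivalent end of the complex: in every codimension $c\le n^{1/4}$ the homology has dimension at most $C^n$, where $C$ is an absolute constant. There is a similar bound for either notion of orientation, for graphs with legs, and for arbitrary local coefficients. The reason is that homology in this range is detected on graphs which fall into small pieces when a few edges are deleted. As applications, we give exponential bounds for the top weight cohomology of the moduli space of curves near the middle degree, and for the number of finite type invariants of links.
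\end{abstract}

\section{Introduction}

Kontsevich's graph homology \cite{Ko1,Ko2} is the common source of several families of invariants. Its trivalent part classifies the rational finite type invariants of homology three spheres (see \cite{lmo}). With small changes in the definition, it gives the finite type invariants of knots and links \cite{bn1,bn2}, the rational homotopy of spaces of long embeddings \cite{at}, the Grothendieck--Teichm\"uller Lie algebra \cite{grt}, and the top weight cohomology of the moduli space of curves \cite{cgp}.

The complex $\g^{(n)}$ is spanned over $\Q$ by oriented connected graphs of rank $n$ whose vertices are at least trivalent. It is graded by the number of vertices, and its boundary operator collapses edges. The top degree $2n-2$ is spanned by the trivalent graphs, and we say that $H_{2n-2-c}(\g^{(n)})$ is the homology in \emph{codimension} $c$.

Conant, Gerlits and Vogtmann \cite{cgv} computed this homology for $n\le 7$, and found only a few classes in codimension $0$ and two in codimension $3$. The computations have since been carried further \cite{bw,eleven}, and the answers remain small. In codimension $0$ the dimension has reached just $13$ at rank $14$. Codimensions $1$ and $2$ vanish through rank $11$, and codimension $3$ has dimension $5$ in rank $10$. On the other hand, Borinsky's formula for the Euler characteristic \cite{borinsky} shows that the total amount of graph homology grows superexponentially. One would like to know whether the first rows of the table really are small, or whether the computations simply stop too early.

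In each fixed codimension there are $n^{n+o(n)}$ graphs. One may discard those with a cut vertex \cite{cgv}, and also those with a separating pair of vertices \cite{tri}, but $n^{n+o(n)}$ graphs are left. In codimension $0$ there is a spanning set indexed by permutations, due to Kneissler \cite{kneissler} and Willwacher \cite{eleven}, and for knots there is the bound of Stoimenow and Zagier \cite{stoimenow,zagier}. These are also of factorial size.

In this paper we take the opposite course, and discard the highly connected graphs. Our main result is

\begin{theorem}\label{main}
There is an absolute constant $C$ such that
$$\dim H_{2n-2-c}(\g^{(n)})\le C^n$$
for all $n\ge 2$ and all $0\le c\le n^{1/4}$.
\end{theorem}

The proof requires graphs with legs and arbitrary local coefficients. We introduce these in Section 2, where the theorem is stated in full generality (Theorem~\ref{general}).

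Section 3 deals with codimension $0$. A graph has \emph{cutwidth} at most $k$ if its vertices can be ordered so that every initial segment is joined to the other vertices by at most $k$ edges. For a typical trivalent graph the cutwidth is proportional to the rank. Using only the IHX relation, we prove

\begin{theorem}\label{width}
Every trivalent graph of rank $n$, with any number of legs, reduces by IHX relations to graphs of cutwidth at most $54\lceil\sqrt n\,\rceil+2$.
\end{theorem}

In Section 4 we pass to higher codimension, by Morse theory on the poset of ways to cut a graph into pieces. Each large piece contributes one degree of vanishing, by Theorem~\ref{width}. To state the outcome, define the \emph{weight} of a set of vertices to be the sum of the numbers $\mathrm{valence}(x)-2$ over its elements $x$.

\begin{theorem}\label{detect}
There is an absolute constant $C$ with the following property. Let $c\le n^{1/3}$ and $\tau=(c+1)^{3/5}n^{4/5}$. Let $\E\subset\g^{(n)}$ be the subcomplex spanned by graphs which cannot be separated into parts of weight at most $C\tau/(c+1)$ by cutting at most $C\tau$ edges. Then the quotient map $\g^{(n)}\to\g^{(n)}/\E$ is injective on homology in codimension $c$.
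\end{theorem}

For instance, in fixed codimension and large rank, a cycle made of graphs with a given positive expansion constant is a boundary. In the last section we count what is left, and give the applications.

\medskip
{\bf Remark.} We do not determine the homology. The tables suggest that for fixed $c$ it grows much more slowly than $C^n$, and our method says nothing when $c$ is proportional to $n$. For graphs with legs of two or more colors, however, an exponential bound is the best possible kind.

\section{Legs and coefficients}

Our graphs are finite and connected, with all vertices at least trivalent. Loops and multiple edges are allowed. A graph may also have \emph{legs}, which are unpaired half-edges; these count toward the valence, but are not edges. Each leg has one of $m\ge1$ colors, and isomorphisms must preserve the colors. A graph of rank $n$ with $s$ legs has total weight
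$$w=2n-2+s,$$
and its \emph{codimension} is $w$ minus the number of vertices.

Graphs of rank $n$ with $s$ legs form a category, whose morphisms are generated by isomorphisms and by collapses of edges which are not loops. A \emph{coefficient system} $M$ is a functor from this category to finite dimensional rational vector spaces which makes every morphism invertible. We write $\dim M$ for the largest dimension of an $M(G)$. When $s=0$, a coefficient system is a representation of $Out(F_n)$.

Let $\det G$ be the top exterior power of the vector space spanned by the edges of $G$, and put
$$\K(M)=\bigoplus_G\big(M(G)\otimes\det G\big)_{Aut(G)},$$
where $G$ runs over isomorphism classes. We grade $\K(M)$ by codimension. The differential is the sum over all ways of splitting a vertex in two, with the new edge placed first. It has degree $-1$, and we denote the homology by $H_c(M)$.

If $s=0$ and $M(G)=\Lambda^nH_1(G;\Q)$, then $\K(M)$ is the dual of $\g^{(n)}$ (see \cite{cv} for the comparison of orientations). Constant coefficients give the dual of the so-called even graph complex. Thus Theorem~\ref{main} is a special case of the following.

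\begin{theorem}\label{general}
There is an absolute constant $C$ such that, for all $n,s,m$, every coefficient system $M$ and every $c\le w^{1/3}$,
$$\dim H_c(M)\le C^w\,w^{C\tau}\,m^s\dim M,\qquad\text{where }\tau=(c+1)^{3/5}w^{4/5}.$$
In particular, after enlarging $C$, we have $\dim H_c(M)\le C^wm^s\dim M$ for $c\le w^{1/4}$.
\end{theorem}

We now say what ``reduces'' means in Theorem~\ref{width}. Let $T$ be a subtree of a trivalent graph $G$. The half-edges at its vertices which do not belong to its edges are its \emph{leaves}. Replacing $T$ by another trivalent tree $T'$ with the same leaves gives a graph $G[T']$. Call a class $\N$ of trivalent graphs \emph{closed} if it contains $G$ whenever some subtree of $G$ is equal, modulo the antisymmetry and IHX relations, to a linear combination of trees $T_i$ with all $G[T_i]\in\N$. We say that $G$ \emph{reduces} to a class of graphs if it lies in the smallest closed class containing them. Reduction is transitive, and a reduction of a subgraph is a reduction of the whole graph. It makes no use of graph automorphisms, and so it is valid for all coefficients:

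\begin{lemma}\label{span}
If every trivalent graph reduces to $\N$, then $H_0(M)$ is spanned by the summands of $\K(M)$ indexed by graphs in $\N$.
\end{lemma}

\begin{proof}
Let $T\subset G$ be a subtree, and fix $\mu\in M(G/T)\otimes\det(G/T)$. Each tree $T'$ with an ordering of its edges gives a class in $H_0(M)$, by transporting $\mu$ to $G[T']$. The three splittings of a tree with one $4$-valent vertex give classes whose sum is zero. For trees with ordered leaves, orienting by an order of the edges is equivalent to orienting by cyclic orders at the vertices, and these relations become the IHX relations. So a relation $T=\sum a_iT_i$ expresses every class carried by $G$ in terms of classes carried by the $G[T_i]$. It follows that the graphs whose classes all lie in the span of $\N$ form a closed class.
\end{proof}

\section{Trivalent graphs}

In this section a \emph{diagram} is a trivalent graph whose legs have distinct names. We will take a diagram apart starting from its legs, and try to keep the number of legs from growing.

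We write rooted trees as iterated Lie brackets, and describe a path by the word which lists the branches attached to it. The IHX relation says that a branch $[A,B]$ may be replaced by $AB-BA$. Lower case letters stand for legs, and capitals for branches which lead to the rest of the diagram. In particular
\begin{align}
[a,[b,Q]]&=abQ+Qba-aQb-bQa,\label{one}\\
[Q,[b,Q']]&=QbQ'+Q'bQ-QQ'b-bQ'Q.\label{two}
\end{align}

There are three kinds of pieces that we remove.
\begin{itemize}
\item A \emph{fork} is a vertex carrying two legs.
\item A \emph{chord} is a path with word $ab$. Its two ends are its \emph{outputs}.
\item A \emph{comb} on a set of legs $P=\{v_1,\dots,v_j\}$ is a path with word
$$v_1Q_1v_2Q_2\cdots Q_{j-1}v_j,$$
where the $Q_i$ are single edges. Its \emph{outputs} are these edges and the two ends $Q_0,Q_j$ of the path.
\end{itemize}
For chords and combs we require that deleting the vertices of the path leaves a connected diagram, the \emph{remainder}, to which all the outputs are attached. The outputs become legs of the remainder. For a chord $ab$ we give the output next to $a$ the name $a$, and the other one the name $b$. Removing a chord thus preserves the set of legs and lowers the rank by one. Removing a comb on $P$ adds one leg and lowers the rank by $|P|$.

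Given a set $Y$ of legs, call a diagram \emph{$Y$-short} if it has a fork or chord involving a leg of $Y$. Call it \emph{short} if it has any fork or chord.

\begin{lemma}\label{slide}
\emph{(a)} Let $a$ be a leg of a diagram with more than one vertex. The diagram reduces to diagrams with a fork at $a$ or a comb on $\{a\}$.

\emph{(b)} A short diagram of positive rank with at least three legs reduces to diagrams with a chord.
\end{lemma}

\begin{proof}
Consider a branch all of whose leaves are legs. If its point of attachment is not on a cycle, we push it in one direction, using IHX to move it past each vertex that it meets. In every term it eventually lands on a cycle or on a leg. Applied to the single leg $a$, this proves (a). For (b), start with a fork. Each time the branch lands on a leg, we add that leg to the branch and begin again. Since the rank is positive, we end with a branch attached to a cycle. Expand it into words along the cycle. The first two letters of each word form a chord.
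\end{proof}

The computations below take place in a subtree whose complement is connected and is attached to every leaf that is not a leg. The connectivity required of chords and combs then holds automatically in all the terms. Write $\equiv$ for equality of such trees modulo $Y$-short terms. For $y\in Y$ and any other legs $a,b$ we have
\begin{equation}\label{rules}
ya\equiv ay\equiv0,\qquad yQa\equiv-aQy,\qquad yQab\equiv baQy\equiv0.
\end{equation}
The second rule follows from (\ref{one}), since the branch $[y,[a,Q]]$ contains a chord, and the third follows from the first two. (These rules are familiar from Kostrikin's theory of sandwiches in Lie algebras \cite{kostrikin}.) If we take $Y$ to be the set of all legs, the second rule lets us permute the legs of a comb. We may then shorten the comb, so that
\begin{itemize}
\item[$(*)$] a diagram with a comb on $P$ reduces to short diagrams and diagrams with a comb on any given subset of $P$, in any given order.
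\end{itemize}

\begin{lemma}\label{pull}
Let $D$ have a chord or comb which does not involve the leg $y$, and suppose that the remainder is $\{y\}$-short.

\emph{(a)} In the case of a chord, $D$ reduces to $\{y\}$-short diagrams.

\emph{(b)} In the case of a comb on $P$, $D$ reduces to short diagrams and diagrams with a comb on $P\cup\{y\}$.
\end{lemma}

\begin{proof}
If the partner of $y$ in the remainder is not an output, then $D$ is itself $\{y\}$-short. Suppose that it is an output. In case (a), $D$ contains a word $aby$ or $abQy$, and (\ref{rules}) applies. In case (b), if the output is an end of the comb, then the word of the comb continues with $y$ or with $Qy$, which gives a chord or a longer comb. Otherwise the output lies between two legs of the comb, and is a branch $[y,Q]$ or $[Q,[y,Q']]$. The first expands into short terms. By (\ref{two}), the second expands into two short terms and two combs on $P\cup\{y\}$.
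\end{proof}

Say that a leg $z\notin Y$ is \emph{flanked} by $Y$ if there is a comb
$$y_1Q_1y_2Q_2\,z\,Q_3y_3Q_4y_4\qquad\text{with all } y_i\in Y.$$
The next lemma contains the one cancellation on which the argument depends.

\begin{lemma}\label{flank}
Let $R$ be a diagram in which $z$ is flanked by $Y$.

\emph{(a)} If $R$ is the remainder of a chord of $D$ which does not involve $Y$, then $D$ reduces to $Y$-short diagrams and diagrams in which $z$ is flanked by $Y$.

\emph{(b)} Let $D$ be obtained from $R$ by attaching the branch $[o,[u,[Q,[v,Q']]]]$ at $z$, where $o,u,v$ are new legs and $Q,Q'$ are joined to two other legs of $R$ outside $Y$. Then $D$ reduces to $Y$-short diagrams.
\end{lemma}

\begin{proof}
(a) We may assume that the chord is $zb$, since otherwise the comb is a comb of $D$. Seen from the comb, the chord is a branch $[z,[b,Q]]$. By (\ref{one}) and (\ref{rules}) it may be replaced by $-zQb-bQz$. In the first term move $b$ past $y_3$ and $y_4$, and in the second move it past $y_2$ and $y_1$. In both cases $z$ is then flanked.

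(b) Put $W_b=[Q,[b,Q']]$. For an ordering $x_1,\dots,x_7$ of the legs $o,u,v,y_1,\dots,y_4$, define
$$\langle x_1\cdots x_7\rangle=x_1Q_1x_2Q_2x_3\,(Qx_4Q'+Q'x_4Q)\,x_5Q_3x_6Q_4x_7 .$$
As in (a), the branch $[o,[u,W_v]]$ may be replaced by $-oW_vu-uW_vo$. Expand $W_v$ by (\ref{two}). The terms in which $v$ is next to $o$ or $u$ vanish by the third rule in (\ref{rules}), and so
\begin{equation}\label{twoterms}
D\equiv-\langle y_1y_2\,o\,v\,u\,y_3y_4\rangle-\langle y_1y_2\,u\,v\,o\,y_3y_4\rangle .
\end{equation}

We claim that the symbol is alternating. By (\ref{rules}) it changes sign when some $y_i$ is exchanged with a neighbor. There is also a second move. If $x_3$ and $x_5$ lie in $Y$, then by (\ref{two}) the middle factor may be replaced by the single branch $W_{x_4}$. Hence, for $y,y',y''\in Y$,
\begin{align*}
\langle x\,a\,y\,b\,y'y''x'\rangle&\equiv xQ_1\,a\,Q_2\,y\,W_b\,y'Q_3\,y''Q_4x'\\
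&\equiv-\,xQ_1\,y\,Q_2\,y'W_b\,y''Q_3\,a\,Q_4x'\equiv-\langle x\,y\,y'b\,y''a\,x'\rangle,
\end{align*}
where we used the second rule in (\ref{rules}) three times. This move is a $4$-cycle. So both moves are odd permutations, and both change the sign. Moves of the first kind connect any two orderings in which $o,u,v$ have the same relative order. A move of the second kind exchanges two consecutive legs $a,b$ in that order, the third being $x$ or $x'$. Thus the moves connect all orderings, which proves the claim. The two terms of (\ref{twoterms}) therefore cancel.
\end{proof}

We can now show that a diagram with many legs reduces to short diagrams and diagrams with a long comb. For the induction we need to be able to prescribe almost all the legs of the comb. By convention, every diagram has a comb on the empty set.

\begin{proposition}\label{combs}
Fix an integer $r\ge1$ and put $e(n)=3\lceil n/r\rceil$. Let $D$ be a diagram of rank $n$ with at least $8r$ legs, where $2e(n)\le r$. Let $S$ be a set of at most $2r$ legs. Then $D$ reduces to short diagrams and diagrams with a comb on a subset of $S$ which omits at most $e(n)$ elements.
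\end{proposition}

\begin{proof}
We use induction on $n$. A tree is short, so let $n\ge1$ and $e=e(n)\ge3$. We may assume that $|S|>e$. Let $\T$ be the class of diagrams of rank $n$, with the given legs, for which the conclusion holds. Call a set of legs $P$ \emph{good} if every such diagram with a comb on $P$ lies in $\T$. By $(*)$, a set which contains a good set is good. In particular $P$ is good if $|S\setminus P|\le e$. It is also good if $|P|>n$, since there are then no combs on $P$. By Lemma~\ref{slide}(a), it is enough to find a good set with one element.

Let $P$ and $Y$ be disjoint and nonempty, with $|P|\le n$. Put $e_P=e(n-|P|)$, so that $e_P\le e$, and $e_P\le e-3$ if $|P|\ge r$. We first prove two rules.

\medskip
\emph{Rule 1.} Let $|Y|\le2r$. If $P\cup\{y\}$ is good for all $y\in Y$, and every subset of $Y$ which omits at most $e_P$ elements is good, then $P$ is good.

\emph{Rule 2.} Let $|P|\ge r$ and $|Y|=e+1$, and let $u,v$ be two elements of $P$. If $(P\setminus\{u,v\})\cup\{y\}$ is good for all $y\in Y$, then $P$ is good.
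\medskip

In both cases the sets $P\cup\{y\}$ are good. Let $D$ have a comb on $P$. Suppose that we remove the comb, and then a sequence of chords which do not involve $Y$, leaving a diagram $R$. We show that $D\in\T$ by induction on the rank of $R$; the empty sequence then gives the rules.

Suppose first that $R$ is short. By Lemma~\ref{slide} it reduces to $Y$-short diagrams and diagrams with a chord not involving $Y$. (If $R$ is a tree, use part (a) with $a\in Y$.) For the former $D\in\T$ by Lemma~\ref{pull}, and for the latter by induction. So from now on we may ignore terms in which $R$ is short. Notice that the proposition is already known for $R$, whose rank is at most $n-|P|$.

For Rule 1, apply the proposition to $R$ and the set $Y$. The resulting comb is also a comb of $D$, on a good set, and we are done.

For Rule 2, let the comb of $D$ be $v_1Q_1\cdots Q_{j-1}v_j$, with ends $Q_0$ and $Q_j$. Let $O$ be the set of its last $2e-3$ outputs. Then $Q_0\notin O$, since $2e-3\le r\le j$. We regard $O$ as a set of legs of $R$, and apply the proposition to $R$ and the set $Y\cup O$, which has $3e-2\le2r$ elements. We may thus assume that $R$ has a comb which includes four legs of $Y$ and a set $O'\subset O$ of $e-1$ legs.

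Next we rearrange the comb on $P$, without changing its remainder, so that $Q_{j-2}\in O'$. Seen from $Q_0$, the comb is the bracket $[v_1,[Q_1,[v_2,\dots[v_j,Q_j]\cdots]]]$. Modulo short terms this equals
$$[\bar Q_1,[\bar Q_2,\dots[\bar Q_{j-1},\bar Q_j]\cdots]],\qquad\text{where }\bar Q_i=[v_i,Q_i].$$
Treat the $\bar Q_i$ as letters, and consider the inner bracket formed by the letters from $O$. By the Jacobi identity it is a combination of Lie monomials in elements $[A_1,[A_2,\dots[A_k,B]\cdots]]$, where $k\ge0$, the $A_i$ come from $O'$, and $B$ comes from $O\setminus O'$. Since $|O'|>|O\setminus O'|>0$, each monomial contains such an element with $k\ge2$, and hence a bracket $[A,[A',B]]$. Applying the Jacobi identity again, the whole expression becomes a combination of terms obtained from such a bracket by adding the other letters one at a time. Modulo short terms, each of these is a comb on $P$ whose output $Q_{j-2}$ is a leg $z\in O'$. By (\ref{rules}) we may also arrange that $v_{j-1}=u$ and $v_j=v$.

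By $(*)$ we may now assume that $z$ is flanked by $Y$ in $R$. By Lemmas~\ref{flank}(a) and~\ref{pull}, we may even assume that $z$ is flanked in the remainder of the comb on $P$. Remove from $D$ only the shorter comb $v_1Q_1\cdots v_{j-2}$, and call its last output $o$. What is left is the diagram of Lemma~\ref{flank}(b), so it reduces to $Y$-short diagrams. By Lemma~\ref{pull}(b), $D$ reduces to short diagrams and diagrams with a comb on some $(P\setminus\{u,v\})\cup\{y\}$. This proves Rule 2.

Let $Z$ be the set of legs outside $S$, so that $|Z|\ge6r$. We finish in three steps.

First, $P$ is good if $|P\cap Z|\ge r+2|S\setminus P|$. This follows by induction on $|S\setminus P|$: when this number exceeds $e$, apply Rule 2 with $u,v\in Z$ and $Y\subset S\setminus P$. In particular every subset of $Z$ with at least $5r$ elements is good.

Second, every $P\subset Z$ with $r\le|P|<5r$ is good, by downward induction on $|P|$. Indeed, for distinct $u,v\in S$ the set $P\cup\{u,v\}$ is good, by Rule 2 with $Y\subset Z\setminus P$. Then $P\cup\{u\}$ is good, by Rule 1 with $Y=S\setminus\{u\}$. Hence $P$ is good, by Rule 1 with $Y=S$.

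Third, every $P\subset Z$ with $1\le|P|<r$ is good, again by downward induction. Here we apply Rule 1 to a set $Y\subset Z\setminus P$ of size $2r$. The subsets of $Y$ which occur have at least $r$ elements, and so are good by the second step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{width}]
Suppose first that there are no legs, and let $r=6\lceil\sqrt n\,\rceil$, so that $2e(n)\le r$. Cut a nonseparating edge to get a diagram with two legs. We remove its vertices a few at a time, at each stage reducing the diagram which is left, until only one vertex remains. If there are fewer than $8r$ legs, we use Lemma~\ref{slide}(a) and remove one vertex. Otherwise we use Proposition~\ref{combs} with $|S|=2r$, and remove a fork, a chord, or a comb on at least $r$ legs. Forks and chords do not increase the number of legs. A long comb adds one leg, but it lowers the rank by at least $r$. So the number of legs never exceeds $8r+n/r$. If we remove each path one vertex at a time, it is temporarily larger by at most $2$. The order of removal shows that the cutwidth is at most $8r+n/r+2\le9r$.

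Now let $G$ have legs, and let $n\ge2$. Then $G$ consists of a trivalent graph without legs, its \emph{core}, with trees hanging from the edges. Given a subtree $T$ of the core, we can use IHX to push the hanging trees off the edges of $T$, away from a fixed vertex (compare \cite{kuperberg}). After this, any relation for $T$ can be applied in $G$ itself. So reductions of the core lift to $G$, and we may assume that the core has cutwidth at most $9r$. If $n=1$ we take the cycle as the core, and if $n=0$ a path between two legs. Finally, expand the hanging trees into words along the core. Apart from its legs, the resulting graph is a subdivision of the core, and its cutwidth is at most $54\lceil\sqrt n\,\rceil+2$.
\end{proof}

\begin{corollary}\label{bisect}
A trivalent graph with $N\ge2$ vertices reduces to graphs whose vertices can be divided into two sets, of sizes $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$, which are joined by at most $110\sqrt N$ edges. The same holds for disconnected graphs.
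\end{corollary}

\begin{proof}
Each component has rank at most $N$. Apply the theorem to the components and concatenate the orders.
\end{proof}

\section{Cutting graphs into pieces}

Fix $n,s,m$, a coefficient system $M$, a codimension $c$, and an even integer $L\ge c+2$. A \emph{piece} of a graph $G$ is a set of vertices of weight at most $L$ which spans a connected subgraph. It is \emph{large} if its weight exceeds $L/2$. A \emph{decomposition} of $G$ is a partition of the vertices into pieces, and an edge is \emph{crossing} if it joins two different pieces. The decompositions form a poset $\Pi(G)$, in which $\sigma<\pi$ if $\sigma$ is finer than $\pi$.

Choose an irrational number $p$ between $110\sqrt L$ and $110\sqrt L+1$, and define the \emph{cost} of a decomposition by
$$\Phi(\pi)=\#\{\text{crossing edges}\}+p\cdot\#\{\text{large pieces}\}.$$
Two distinct comparable decompositions have different numbers of crossing edges, and hence different costs. We will use $\Phi$ as a Morse function, in the manner of \cite{bb}.

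Splitting a vertex does not change weights, so it induces a map $\Pi(G)\to\Pi(G')$ which preserves order and cost. We therefore have a double complex
$$\X=\bigoplus_G\big(M(G)\otimes\det G\otimes C_*(\Pi(G))\big)_{Aut(G)},$$
where $C_*$ denotes the simplicial chains of the order complex. If all vertices of $G$ have weight at most $L$, then $\Pi(G)$ has a least element and is contractible. Otherwise it is empty, and this does not happen in codimension at most $c+1$. Hence the augmentation $\X\to\K(M)$ is an isomorphism on homology in degree $c$.

Let $\X^t\subset\X$ be the subcomplex spanned by chains all of whose elements have cost at most $t$.

\begin{proposition}\label{cheap}
If $t=9cL+cp+p\,(4w/L+1)^2$, then $H_c(\X^t)\to H_c(M)$ is surjective.
\end{proposition}

To prove this, we describe the graded pieces of the filtration by cost. Every chain has a unique element $\pi$ of highest cost. The rest of the chain consists of a chain in each of the posets
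$$\Pi^-=\{\sigma<\pi:\Phi(\sigma)<\Phi(\pi)\},\qquad \Pi^+=\{\rho>\pi:\Phi(\rho)<\Phi(\pi)\},$$
and either of these may be empty. Write $\hat C$ for the augmented chain complex of a poset, graded by the number of elements in a chain.

The \emph{shape} $\Sigma$ of $(G,\pi)$ is the graph whose vertices are the pieces and whose edges are the crossing edges, together with the rank and the number of legs of each piece. Each piece $B$ spans a graph $G_B$, in which we regard every crossing half-edge as an extra leg with a color of its own. The pair $(G,\pi)$ is recovered from $\Sigma$ and the $G_B$, and these can be chosen independently. So the associated graded complex is a direct sum over shapes, and the summand for $\Sigma$ is the complex of $Aut(\Sigma)$-coinvariants of
$$\X_\Sigma=\bigoplus_{(G_B)}\big(M(G)\otimes\det G\otimes\hat C(\Pi^-)\big)_{\prod Aut(G_B)}\otimes\hat C(\Pi^+).$$
Note that $\Pi^+$ depends only on $\Sigma$. We will use Quillen's fiber lemma \cite{quillen}: an order preserving map $f$ of posets is a homotopy equivalence if all the sets $\{x:f(x)\le y\}$ are contractible, or if all the sets $\{x:f(x)\ge y\}$ are.

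\begin{lemma}\label{large}
If $\Sigma$ has more than $c$ large pieces, then $\X_\Sigma$ has no homology in degrees at most $c$.
\end{lemma}

\begin{proof}
Let $\Delta_B$ be the poset of decompositions of $G_B$ which cost less than the decomposition with one piece. Let $\Pi_0\subset\Pi^-$ consist of the proper refinements of $\pi$ in which each $B$ is either left whole or decomposed by an element of $\Delta_B$. The change in cost is a sum over pieces, so every $\sigma\in\Pi^-$ has $\sigma_B\in\Delta_B$ for some $B$. The poset $\{\rho\in\Pi_0:\rho\ge\sigma\}$ is then contracted by first replacing $\rho_B$ by $\sigma_B$, and next making all other pieces whole. Thus $\Pi_0\to\Pi^-$ is a homotopy equivalence. The order complex of $\Pi_0$ is a subdivision of the join of those of the $\Delta_B$. All of this is compatible with vertex splitting and isomorphisms, so we may replace $\hat C(\Pi^-)$ by $\bigotimes_B\hat C(\Delta_B)$.

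We now have a multicomplex with one direction for each piece, tensored with $\hat C(\Pi^+)$. If all the other pieces are held fixed, $M$ is a coefficient system for $G_B$. The homology in degree $0$ in the direction of $B$ is $H_0$ of the graph complex with these coefficients, modulo the trivalent graphs for which $\Delta_B\neq\emptyset$. Suppose that $B$ is large. A trivalent $G_B$ has at most $L$ vertices. If it is divided as in Corollary~\ref{bisect}, the components of the two halves form a decomposition with no large piece and fewer than $p$ crossing edges, that is, an element of $\Delta_B$. By Lemma~\ref{span} the homology in degree $0$ vanishes, whatever the coefficient system.

The homology in one direction is again a coefficient system for the remaining pieces. Taking homology in one direction at a time, we see that each large piece contributes at least $1$ to the total degree.
\end{proof}

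Call a union of two or more pieces of $\pi$ \emph{profitable} if it is itself a piece, and merging it lowers the cost.

\begin{lemma}\label{merge}
Suppose that, given any $2c$ or fewer profitable sets, there is a profitable set disjoint from all of them. Then $\X_\Sigma$ has no homology in degrees at most $c$.
\end{lemma}

\begin{proof}
It is enough to show that the reduced homology of $\Pi^+$ vanishes below dimension $c$. Let $F$ be the flag complex whose vertices are the profitable sets, two of them being adjacent if they are disjoint or nested. Merging the maximal members of a simplex gives an order preserving map from the simplices of $F$ to $\Pi^+$. Every $\rho\in\Pi^+$ has a profitable piece, and the simplices with image at most $\rho$ form a cone on that vertex. So $F\simeq\Pi^+$.

By hypothesis, any $2c$ or fewer vertices of $F$ have a common neighbor. Such a flag complex has no reduced homology below dimension $c$ (compare \cite{meshulam}). For $c=0$ this says that it is nonempty. For $c>0$, begin with the star of a vertex $x$ and add the other vertices $y$ one at a time. The link along which $y$ is attached is a flag complex containing all common neighbors of $x$ and $y$, so it satisfies the hypothesis for $c-1$. By induction, coning it off creates no homology below dimension $c$.
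\end{proof}

\begin{proof}[Proof of Proposition~\ref{cheap}]
We show that a decomposition $\pi$ to which neither lemma applies has cost at most $t$. It will follow that $H_c(\X/\X^t)=0$.

Such a $\pi$ has at most $c$ large pieces, and there are at most $2c$ profitable sets whose union meets every profitable set. Let $U$ be the union of these sets and the large pieces. It has weight at most $3cL$. The valence of a vertex is at most three times its weight, so at most $9cL$ edges meet $U$.

The pieces outside $U$ have weight at most $L/2$, and no union of them is profitable. Call them \emph{medium} or \emph{small} according as their weight does or does not exceed $L/4$. No edge joins two small pieces, since their union would be profitable. Collect the small pieces into groups of weight at most $L/2$, all but one of which have weight more than $L/4$, and let each medium piece be a group by itself. There are at most $4w/L+1$ groups. A medium piece, together with its neighbors in any one other group, is a piece. Merging it creates at most one large piece and is not profitable, so fewer than $p$ edges join the medium piece to that group. Hence there are at most $p\,(4w/L+1)^2$ crossing edges outside $U$. The large pieces add at most $cp$ to the cost.
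\end{proof}

We now choose $L$. Let $c\le w^{1/3}$. We may assume that $w$ is large, since the constants in our theorems take care of the remaining cases. Let $L$ be the least even integer above $(w^2/(c+1))^{2/5}$. Then $c+2\le L\le w$, and $w^2L^{-3/2}\le(c+1)L$. With $\tau=(c+1)^{3/5}w^{4/5}$, this gives
\begin{equation}\label{sizes}
L=O\big(\tau/(c+1)\big),\qquad t=O\big((c+1)L\big)=O(\tau).
\end{equation}
Here and below all implied constants are absolute.

\begin{proof}[Proof of Theorem~\ref{detect}]
A way of cutting a collapsed graph lifts to the original graph, so $\E$ is a subcomplex. Take $s=0$ and $M=\Lambda^nH_1$. The dual of $\g^{(n)}/\E$ is the subcomplex of $\K(M)$ spanned by the graphs which can be cut as in the statement. If $C$ is large enough, then by (\ref{sizes}) this subcomplex contains the image of $\X^t$. Its homology therefore maps onto $H_c(M)$, and the theorem follows by duality.
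\end{proof}

\section{Counting}

We first count trivalent graphs, by the usual argument for graphs with small separators (see for instance \cite{dn}).

\begin{lemma}\label{count}
There is an absolute constant $C_1$ such that every trivalent graph with $N$ vertices reduces to graphs which, when their legs are erased, belong to a fixed list of at most $C_1^N$ graphs.
\end{lemma}

\begin{proof}
We allow disconnected graphs. Let $\N_1$ consist of a vertex and a vertex with a loop. Let $\N_N$ consist of all graphs obtained by joining a member of $\N_{\lfloor N/2\rfloor}$ to a member of $\N_{\lceil N/2\rceil}$ with at most $110\sqrt N$ edges. Apply Corollary~\ref{bisect}, and then apply induction to the two halves, regarding the edges between them as legs. This reduces the graph to the list $\N_N$. The numbers $\ell(N)=\log|\N_N|$ satisfy
$$\ell(N)\le\ell(\lfloor N/2\rfloor)+\ell(\lceil N/2\rceil)+O(\sqrt N\log N).$$
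Since $\sum_k k\,2^{-k/2}$ converges, $\ell(N)=O(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Proposition~\ref{cheap} it is enough to bound $H_c(\X^t)$. Filter $\X^t$ by the length $k$ of the chain $\pi_0<\dots<\pi_k$. Only the terms with $k\le c$ matter. The associated graded complex is a direct sum, indexed by the shape of $\pi_0$ together with the chain of coarsenings. The shape has at most $t$ edges and $t+1$ vertices. The chain is determined by saying, for each edge of the shape, at which stage it stops being a crossing edge, if it does. So there are $w^{O(t)}$ summands. Each is a complex of coinvariants of a multicomplex, which has the graph complex of $G_B$ in the direction of each piece $B$ of $\pi_0$.

Suppose that $B$ has weight $w_B$, and carries $s_B$ legs of $G$ and $b_B$ crossing half-edges. There are at most $m^{s_B}(3w)^{b_B}$ ways to color the legs of a given graph $G_B$. For every coefficient system $M'$ on these graphs, Lemmas~\ref{span} and~\ref{count} give
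$$\dim H_0(M')\le C_1^{w_B}\,m^{s_B}(3w)^{b_B}\dim M'.$$
In positive degree $q$ we simply count all graphs of weight at most $L$, and get
$$\dim H_q(M')\le w^{O(L)}\,m^{s_B}(3w)^{b_B}\dim M'.$$

Now take homology in one direction at a time. There are at most $(t+2)^c$ ways to distribute a total degree of at most $c$ among the pieces, and in each of them at most $c$ pieces have positive degree. Since $\sum w_B=w$, $\sum s_B=s$ and $\sum b_B\le2t$, we find
$$\dim H_c(\X^t)\le C_1^w\,w^{O(t+cL)}\,m^s\dim M.$$
The first assertion now follows from (\ref{sizes}). If $c\le w^{1/4}$, then $\tau=O(w^{19/20})$, so $\tau\log w=O(w)$.
\end{proof}

The hairy graph complexes of \cite{at} are covered by the theorem, with $m=1$ and $\dim M=1$. We close with two other applications.

Chan, Galatius and Payne \cite{cgp} identify $\mathrm{Gr}^W_{6g-6}H^{6g-6-k}(\mathcal M_g;\Q)$ with the homology of the even graph complex at graphs of rank $g$ with $k$ edges. (This homology is the same whether or not loops are allowed \cite{grt}.) Such graphs have codimension $3g-3-k$, and so we have the following.

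\begin{corollary}
There is an absolute constant $C$ such that
$$\dim\mathrm{Gr}^W_{6g-6}H^{3g-3+c}(\mathcal M_g;\Q)\le C^g$$
for all $g\ge2$ and $0\le c\le g^{1/4}$.
\end{corollary}

Thus the superexponentially many top weight classes found in \cite{borinsky} almost all lie more than $g^{1/4}$ degrees above the middle.

The rational finite type invariants of framed string links with $m$ components have as associated graded space the dual of the symmetric algebra on connected Jacobi diagrams, with legs of $m$ colors \cite{bn1,bn2}. The invariants of closed links form a subspace.

\begin{corollary}
There is an absolute constant $C$ such that the rational finite type invariants of order at most $d$ of links, or of string links, with $m$ components span a space of dimension at most $(Cm^2)^d$.
\end{corollary}

\begin{proof}
Apart from the single edge, a connected Jacobi diagram of degree $d$ is a trivalent graph with $w+s=2d$. For each $s$ these diagrams span $H_0(M)$, for a one dimensional coefficient system $M$. So the connected part has dimension at most $(C'm^2)^d$ in degree $d\ge1$. Passing to the symmetric algebra and summing over degrees only changes the constant.
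\end{proof}

For string links with $m\ge2$ components, the tree diagrams alone, which correspond to Milnor's invariants \cite{hm}, grow exponentially with $d$. So the growth of their finite type invariants is exactly exponential.

\end{document}
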